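\documentclass{amsart}
\usepackage{amsmath, amssymb, hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ad}{\operatorname{ad}}

\title{Thin triangles and Fekete points of Laplace eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $e_1,\ldots,e_N$ be the Laplace eigenfunctions of frequency at most $\lambda$ on a closed Riemannian manifold of dimension $n$. Fekete points are points $x_1,\ldots,x_N$ which maximize $|\det(e_j(x_k))|$. Ortega-Cerd\`a and Pridhnani proved that they equidistribute, provided that products of eigenfunctions satisfy an exact band-limiting condition. We prove equidistribution on every closed manifold, with the optimal exponent: the $\infty$-Wasserstein distance to the volume measure is $O(\lambda^{-1+\epsilon})$. The number of points in a ball of radius $r \geq \lambda^{-1}$ obeys Weyl's law with error $O((\lambda r)^{n-1+\epsilon})$. The exact condition is replaced by the triangle inequality for the frequencies in a triple product, which holds on any manifold up to a rapidly decaying tail.
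\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}

Throughout, $M$ is a closed, connected, smooth Riemannian manifold of dimension $n \geq 2$. We fix a real orthonormal basis of eigenfunctions $e_1, e_2, \ldots$ with $\Delta e_j = -\lambda_j^2 e_j$ and $0 = \lambda_1 < \lambda_2 \leq \cdots$. For $\lambda \geq 1$ we write
\[
	E_\lambda = \operatorname{span}\{e_j : \lambda_j \leq \lambda\} \qquad \text{ and } \qquad N = \dim E_\lambda.
\]
A set $X = \{x_1,\ldots,x_N\} \subset M$ is a \emph{Fekete set} for $E_\lambda$ if it maximizes
\begin{equation}\label{determinant}
	\left| \det \big(e_j(x_k)\big)_{j,k = 1}^N \right|.
\end{equation}
Fekete sets are a classical choice of nodes for interpolation and numerical integration (see \cite{SW} for the sphere). They are also the most probable configurations of $N$ free fermions in their ground state. Our question is the following: \emph{Do Fekete sets become uniformly distributed on $M$ as $\lambda \to \infty$, and how quickly?}

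On the round sphere, equidistribution was proved by Marzo and Ortega-Cerd\`a \cite{MO} using Landau's density theory \cite{Landau}. It also follows from the theorem of Berman, Boucksom, and Witt Nystr\"om \cite{BBW} on sections of holomorphic line bundles. In that complex setting, Lev and Ortega-Cerd\`a \cite{LO} found the optimal rate for a positive line bundle. Dinh, Ma, and Nguy\^en \cite{DMN} and Vu \cite{Vu} obtained rates, with small exponents, for compact subsets such as the real sphere. All of these arguments use that the spaces in question form a graded algebra.

The Riemannian problem was taken up by Ortega-Cerd\`a and Pridhnani \cite{OP}. They established Landau's necessary density conditions on every closed manifold. They proved equidistribution of Fekete sets, without a rate, only for \emph{admissible} manifolds, meaning those for which
\begin{equation}\label{product property}
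	E_\lambda \cdot E_{\epsilon\lambda} \subset E_{(1 + C\epsilon)\lambda} \qquad \text{ for all $\lambda \geq 1$ and $0 < \epsilon < 1$.}
\end{equation}
Flat tori and compact two-point homogeneous spaces are admissible. In general, however, a product of eigenfunctions has an infinite expansion. This happens already on hyperbolic surfaces \cite{Sarnak, Reznikov}. To our knowledge, equidistribution without \eqref{product property} has remained open. We prove it here for every $M$.

\subsection{Fekete points and the triangle inequality}

Wyman \cite{Wyman} showed that the triple products $\langle e_i e_j, e_k \rangle$ are governed by the triangles with side lengths $\lambda_i, \lambda_j, \lambda_k$, and that they are negligible when no such triangle exists. (See \cite{LSS} for an earlier bound and \cite{WXZ} for products of more factors.) In particular, by \cite[Corollary 1.4]{Wyman}, for all $\epsilon, A > 0$,
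\begin{equation}\label{wyman}
	\sum_{\lambda_k \geq (1+\epsilon)(\tau_1 + \tau_2)} |\langle e_i e_j, e_k \rangle|^2 \leq C_{\epsilon,A} (\tau_1 + \tau_2)^{-A} \qquad \text{ if $\lambda_i \leq \tau_1$ and $\lambda_j \leq \tau_2$.}
\end{equation}
Our starting point is that this approximate triangle inequality can do the work of \eqref{product property}. The torus shows how it enters.

\begin{example}\label{torus example}
On $\R^n/2\pi\Z^n$, the triangle inequality in $\Z^n$ gives $\psi E_{\lambda - \nu} \subset E_\lambda$ for $\psi \in E_\nu$ and $1 \leq \nu \leq \lambda$. So multiplication by $\psi$ sends all but $O(\nu \lambda^{n-1})$ dimensions of $E_\lambda$ back into $E_\lambda$. There are two natural ways to turn it into an operator on $E_\lambda$. If we follow it by interpolation at $X$, we get an operator with eigenvalues $\psi(x_1), \ldots, \psi(x_N)$. If we follow it by orthogonal projection, we get a Toeplitz operator which does not depend on $X$. The two differ by an operator of rank $O(\nu\lambda^{n-1})$, whose norm is at most a power of $\lambda$ when $X$ is a Fekete set. This is too large for a comparison of traces. In a comparison of log-determinants, on the other hand, each exceptional dimension costs only $O(\log \lambda)$.
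\end{example}

The best estimates come from taking $\nu$ much smaller than $\lambda$. The relevant triangles then have one short side and two long, nearly equal sides. Such thin triangles are not resolved by \eqref{wyman}, so we will use a form of the triangle inequality which is uniform as they collapse (Lemma \ref{thin triangles}).

\subsection{Statement of results}

We need only one property of Fekete sets.

\begin{definition}
A set $X = \{x_1,\ldots,x_N\}$ is \emph{unisolvent} for $E_\lambda$ if \eqref{determinant} is nonzero. Its \emph{Lagrange functions} are the $\ell_k \in E_\lambda$ with $\ell_k(x_j) = \delta_{jk}$, and we set
\[
	\Lambda = \Lambda(X) = \max_k \|\ell_k\|_\infty \geq 1.
\]
\end{definition}

By Cramer's rule, $|\ell_k(y)|$ is the factor by which \eqref{determinant} changes when $x_k$ is moved to $y$. Hence
\[
	\Lambda(X) = 1 \qquad \text{ for every Fekete set $X$.}
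\]

For probability measures $\mu$ and $\mu'$ on $M$, let $W_\infty(\mu,\mu')$ be the infimum, over all couplings of $\mu$ and $\mu'$, of the essential supremum of the distance $d(x,y)$. It dominates every other Wasserstein distance. Our first theorem answers the question above.

\begin{theorem}\label{transport theorem}
For every $\epsilon > 0$ there is a constant $C = C(M,\epsilon)$ such that, for every $\lambda \geq 1$ and every set $X$ which is unisolvent for $E_\lambda$,
\[
	W_\infty\left( \frac1N \sum_{k=1}^N \delta_{x_k}, \ \frac{dV}{\vol M} \right) \leq C \Lambda^\epsilon \lambda^{-1+\epsilon}.
\]
In particular, Fekete sets equidistribute on $M$ at the rate $O(\lambda^{-1+\epsilon})$.
\end{theorem}

The exponent $-1$ is optimal on every manifold. Indeed $N = O(\lambda^n)$, so for small $c$ the balls of radius $c/\lambda$ about any $N$ points cover less than half of $M$. We do not know whether the factor $\lambda^\epsilon$ can be removed.

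Our second theorem counts points in balls. Let $c_n$ be $(2\pi)^{-n}$ times the volume of the unit ball in $\R^n$, and let $r_M = \frac{1}{10}\min(1, \inj M)$.

\begin{theorem}\label{ball theorem}
For every $\epsilon > 0$ there is a constant $C = C(M,\epsilon)$ such that, for every set $X$ which is unisolvent for $E_\lambda$ and every ball $B$ of radius $r$ with $\lambda^{-1} \leq r \leq r_M$,
\[
	\big| \#(X \cap B) - c_n \lambda^n \vol B \big| \leq C \Lambda^\epsilon (\lambda r)^{n-1+\epsilon}.
\]
\end{theorem}

Thus Fekete sets equidistribute in shrinking balls as soon as $\lambda r \to \infty$, however slowly. The exponent $n-1$ cannot be lowered in general. On the round sphere, $E_\lambda$ stays the same while $\lambda$ crosses a spectral gap, and for fixed $r$ the main term changes by an amount comparable to $\lambda^{n-1}$.

Since $\Lambda$ enters only through $\Lambda^\epsilon$, the theorems apply to other configurations as well.

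\begin{corollary}\label{corollary}
Fix $\epsilon, A, \beta > 0$. The distance in Theorem \ref{transport theorem} is $O(\lambda^{-1+\epsilon})$, and the error in Theorem \ref{ball theorem} is $O(\lambda^\epsilon (\lambda r)^{n-1})$ for all balls simultaneously, in each of the following cases.
\begin{enumerate}
\item $X$ minimizes the Lebesgue constant $\| \sum_k |\ell_k| \|_\infty$.
\item $X$ is random, with density on $M^N$ proportional to $|\det(e_j(x_k))|^\beta$. Here the bounds hold with probability $1 - O(\lambda^{-A})$.
\end{enumerate}
\end{corollary}

\begin{proof}
It suffices to bound $\Lambda$ by a fixed power of $\lambda$. In (1), comparison with a Fekete set gives $\Lambda \leq N$. In (2) we use an exchange argument, as in \cite{Ameur}. Cramer's rule and Fubini's theorem give $\mathbb E \int_M |\ell_k|^\beta \, dV \leq \vol M$. By \eqref{nikolskii} below, $\mathbb E \Lambda^\beta = O(N\lambda^n) = O(\lambda^{2n})$. Markov's inequality finishes the proof.
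\end{proof}

Our last theorem removes admissibility from the sampling and interpolation properties of Fekete sets proved in \cite{OP}. For $c \in \R^N$, write $\|c\|_{p,\lambda} = (\lambda^{-n} \sum_k |c_k|^p)^{1/p}$, with the maximum norm when $p = \infty$.

\begin{theorem}\label{sampling theorem}
Fix $0 < \eta < 1$. There is a constant $C = C(M,\eta)$ such that the following hold for all $\lambda \geq C$, all Fekete sets $X$ for $E_\lambda$, and all $1 \leq p \leq \infty$.
\begin{enumerate}
\item Every $f \in E_{(1-\eta)\lambda}$ satisfies $C^{-1} \|f\|_p \leq \| f|_X \|_{p,\lambda} \leq C \|f\|_p$.
\item For every $c \in \R^N$, there is $f \in E_{(1+\eta)\lambda}$ with $f|_X = c$ and $\|f\|_p \leq C\|c\|_{p,\lambda}$.
\end{enumerate}
\end{theorem}

Together with Theorem \ref{ball theorem}, this shows that on every closed manifold Fekete sets give sampling and interpolating families whose density is arbitrarily close to the critical density of \cite{OP}.

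\section{Setup for Theorems \ref{transport theorem} and \ref{ball theorem}}

We write $P = \sqrt{-\Delta}$. The notation $a \lesssim b$ means $a \leq Cb$, where $C$ does not depend on $\lambda$, on $X$, or on the center or radius of any ball. The letter $A$ denotes an arbitrarily large exponent, on which $C$ may depend. The standard facts we need about $P$ are collected in Appendix \ref{MULTIPLIERS}.

Fix a unisolvent set $X$. For $j \neq k$, Bernstein's inequality \eqref{bernstein} gives $1 = \ell_j(x_j) - \ell_j(x_k) \lesssim \lambda \Lambda \, d(x_j,x_k)$. So the points are $c/(\Lambda\lambda)$-separated, and
\begin{equation}\label{crude count}
	\#(X \cap B(x,\rho)) \lesssim (\Lambda \lambda \rho)^n \qquad \text{ for $\rho \geq \lambda^{-1}$.}
\end{equation}
We will test $X$ against smooth functions, and we write
\[
	\sigma(\varphi) = \sum_{k=1}^N \varphi(x_k) - c_n \lambda^n \int_M \varphi \, dV.
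\]

\begin{definition}
Let $0 < r \leq 1$. A real function $\varphi$ is a \emph{bump of scale $r$} if it is supported in a ball of radius $r$ and $|\nabla^j \varphi| \leq b_j r^{-j}$ for all $j \geq 0$. The constants $b_j$ are regarded as fixed, and implicit constants may depend on them.
\end{definition}

Both theorems rest on the following estimate, which is proved in Sections \ref{PRODUCTS} and \ref{DETERMINANT}.

\begin{proposition}\label{main prop}
Let $0 < \epsilon \leq 1$. If $\varphi$ is a bump of scale $r$ and $\lambda r \geq 100 \Lambda^\epsilon$, then
\[
	|\sigma(\varphi)| \lesssim \Lambda^\epsilon (\lambda r)^{n-1+\epsilon}.
\]
\end{proposition}

We first deduce the theorems from it. Once and for all, fix a smooth function $\chi : \R \to [0,1]$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$.

\begin{proof}[Proof of Theorem \ref{ball theorem}]
Let $B = B(x_0,r)$ and $\delta = 100\Lambda^\epsilon/\lambda$, and suppose first that $r \geq 2\delta$. For $t \leq r/2$, set
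\[
	h_t^+(x) = \chi\left( \frac{d(x,x_0) - r}{t} \right) \qquad \text{ and } \qquad h_t^-(x) = \chi\left( \frac{d(x,x_0) - r}{t} + 1 \right),
\]
so that $h_t^- \leq \one_B \leq h_t^+$. Let $t$ run through $r/2, r/4, \ldots, t_0$, where $\delta \leq t_0 < 2\delta$. The functions $h^\pm_{r/2}$ are bumps of scale $2r$. For $t \leq r/4$, the difference $h_t^\pm - h_{2t}^\pm$ is supported within $2t$ of $\partial B$, and its derivatives of order $j$ are $O(t^{-j})$. A partition of unity splits it into $O((r/t)^{n-1})$ bumps of scale $t$. By Proposition \ref{main prop},
\[
	|\sigma(h_{t_0}^\pm)| \lesssim \sum_t (r/t)^{n-1} \Lambda^\epsilon (\lambda t)^{n-1+\epsilon} \lesssim \Lambda^\epsilon (\lambda r)^{n-1+\epsilon}.
\]
Since also $\lambda^n \int (h_{t_0}^+ - h_{t_0}^-) \, dV \lesssim \lambda^n r^{n-1} \delta \lesssim \Lambda^\epsilon (\lambda r)^{n-1}$, this case is complete.

Now let $r < 2\delta$. The main term is $O(\Lambda^{n\epsilon})$. If $2\delta \leq r_M$, the first case applied to $B(x_0,2\delta)$ gives $\#(X \cap B) \lesssim \Lambda^{(n+1)\epsilon}$. If $2\delta > r_M$, then $\#(X \cap B) \leq N \lesssim \lambda^n \lesssim \Lambda^{n\epsilon}$. Since $\lambda r \geq 1$, the theorem follows on replacing $\epsilon$ by $\epsilon/(n+1)$.
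\end{proof}

\begin{proof}[Proof of Theorem \ref{transport theorem}]
Let $\epsilon \leq 1/2$ and $\delta = C_0 (\Lambda\lambda)^{2\epsilon}/\lambda$, where $C_0 \geq 100$ is a large constant. We will show that the distance is $O(\delta \log 2\lambda)$, which suffices. We may assume $\delta \leq r_M$. If $C_0$ is large enough, Theorem \ref{ball theorem} shows that the number of points of $X$ in any ball of radius $\delta/2$ is comparable to $(\lambda\delta)^n$. By covering, every ball of radius $\rho \geq \delta$ contains $O((\lambda\rho)^n)$ points.

Let $g_k$ be a smooth probability density which is supported in $B(x_k,\delta)$, is $O(\delta^{-n})$, and is comparable to $\delta^{-n}$ on $B(x_k,\delta/2)$. Then $g = \sum_k g_k$ is comparable to $\lambda^n$ everywhere, and so is its mean $\bar g = N/\vol M$. The empirical measure of $X$ is within $W_\infty$-distance $\delta$ of $N^{-1} g \, dV$. It remains to transport $g$ to $\bar g$.

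Let $\Gamma(x,y)$ be the Green's function of $-\Delta$ with $\int \Gamma(x,y) \, dV(y) = 0$. The smooth vector field
\[
	u(x) = \int_M \nabla_x \Gamma(x,y) \, (g(y) - c_n\lambda^n) \, dV(y)
\]
satisfies $\operatorname{div} u = \bar g - g$. Fix $x$ and recall that $|\nabla_y^j \nabla_x \Gamma(x,y)| \lesssim d(x,y)^{1-n-j}$. We may therefore write each component of $\nabla_x\Gamma(x,\cdot)$ as
\[
	\varphi_0 + \sum_\rho \rho^{1-n} \varphi_\rho,
\]
where $\|\varphi_0\|_1 \lesssim \delta$, where $\rho$ runs over the dyadic numbers in $[\delta,1]$, and where each $\varphi_\rho$ is a sum of $O(1)$ bumps of scale $\rho$. The contribution of $\varphi_0$ to $u(x)$ is $O(\lambda^n\delta)$. For the other terms,
\[
	\left| \int \varphi_\rho \, (g - c_n\lambda^n) \, dV \right| \leq |\sigma(\varphi_\rho)| + \sum_k \left| \int \varphi_\rho g_k \, dV - \varphi_\rho(x_k) \right| \lesssim \frac{\delta}{\rho} (\lambda\rho)^n.
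\]
Here we used Proposition \ref{main prop} and $(\Lambda\lambda)^\epsilon \leq \lambda\delta$ for the first term. The sum over $k$ has $O((\lambda\rho)^n)$ nonzero terms, each of size $O(\delta/\rho)$. Hence $|u| \lesssim \lambda^n \delta \log 2\lambda$.

We conclude by Moser's argument \cite{Moser}. The densities $g^t = (1-t)g + t\bar g$ solve the continuity equation with velocity $-u/g^t$ for $0 \leq t \leq 1$. The time-one flow of this field pushes $g \, dV$ to $\bar g \, dV$, and it moves each point by $O(\delta \log 2\lambda)$.
\end{proof}

\section{Two Estimates for Products}\label{PRODUCTS}

\subsection{The triangle inequality for thin triangles}

The next lemma says that multiplication by a function of frequency $\nu$ can hardly change a frequency by much more than $\nu$, no matter how large that frequency is. Commutator arguments of this kind are familiar from dispersive equations (see \cite{DS, Hani}). We include a proof of the form we need.

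\begin{lemma}\label{thin triangles}
Let $\nu \geq 1$, and let $\psi \in C^\infty(M)$ satisfy $|\nabla^j \psi| \leq b_j \nu^j$ for all $j \geq 0$. Then for all $a \geq 0$ and $\kappa \geq \nu$,
\[
	\big\| \one_{[a+\kappa,\infty)}(P) \, \psi \, \one_{[0,a]}(P) \big\|_{L^2 \to L^2} \lesssim (\nu/\kappa)^A,
\]
uniformly in $a$, $\kappa$, and $\nu$.
\end{lemma}

\begin{proof}
For a differential operator $Y$, write $\ad Y = P^2 Y - Y P^2$ and $Y' = \one_{[a+\kappa,\infty)}(P) Y \one_{[0,a]}(P)$. Differentiating $e^{-tP^2} Y' e^{tP^2}$ in $t$ shows that
\[
	Y' = \int_0^\infty e^{-tP^2} (\ad Y)' e^{tP^2} \, dt,
\]
where $e^{tP^2}$ acts only on $E_a$. It follows that
\[
	\|Y'\| \leq \frac{\|(\ad Y)'\|}{(a+\kappa)^2 - a^2} \leq \frac{\|(\ad Y)'\|}{\kappa(a+\nu)}.
\]
We apply this $k$ times, starting from $Y = \psi$. By induction, $\ad^k \psi$ is a differential operator of order at most $k$, and its coefficients of order $j$ are linear combinations, with fixed smooth coefficients, of derivatives of $\psi$ of order at most $2k - j$. For $f \in E_a$, elliptic regularity gives $\|f\|_{H^j} \lesssim (1+a)^j \|f\|_2$. Hence
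\[
	\|(\ad^k \psi)'\| \lesssim \sum_{j=0}^k \nu^{2k-j} (1+a)^j \lesssim \big(\nu(a+\nu)\big)^k.
\]
The lemma follows by taking $k \geq A$.
\end{proof}

\subsection{Multiplication near the edge of the spectrum}

For the rest of this section and the next, $\varphi$, $r$, and $\epsilon$ are as in Proposition \ref{main prop}, and $\varphi$ is supported in $B = B(x_0,r)$. We write $tB = B(x_0,tr)$ and set
\[
	R = \lambda r, \qquad H = \Lambda R, \qquad K = H^{\epsilon/2}, \qquad \kappa = K/r.
\]
The hypothesis $R \geq 100\Lambda^\epsilon$ gives $1 \leq K \leq R/10$. Thus $1 \leq 1/r \leq \kappa \leq \lambda/10$.

For integers $-3 \leq a \leq 1$, consider the spectral cutoffs
\[
	S_a = \chi\left( \frac{P - \lambda}{\kappa} - a \right).
\]
The multiplier of $S_a$ equals $1$ up to $\lambda + a\kappa$ and vanishes from $\lambda + (a+1)\kappa$ on. Integrating the kernel bound of Lemma \ref{kernel lemma}, and using $\lambda/\kappa \leq R$, we find
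\begin{equation}\label{locality}
	|S_a f(x)| \lesssim R^n \big(1 + \kappa \, d(x,\supp f)\big)^{-A} \|f\|_\infty.
\end{equation}
The function $\psi = e^\varphi - 1$ is again a bump of scale $r$ supported in $B$. We define
\[
	T = (1 - S_{-1}) \psi S_{-3}, \qquad Q = S_0 - S_{-3}, \qquad w(x) = \left(1 + \frac{d(x,x_0)}{r}\right)^{n+1}.
\]
The operator $T$ consists of triple products which violate the triangle inequality, and so it should be small. The operator $Q$ lives on the frequencies in $[\lambda - 3\kappa, \lambda + \kappa]$, and so it should have few degrees of freedom on $B$. The next lemma confirms both statements. The second part is a version of Landau's count of the eigenvalues of a concentration operator \cite{Landau}.

\begin{lemma}\label{edge lemma}
The following hold for all $f \in L^\infty(M)$.
\begin{enumerate}
\item $|Tf(x)| \lesssim K^{-A} R^{2n} w(x)^{-2} \|f\|_\infty$ for all $x \in M$.
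\item There is a linear operator $F : L^\infty(M) \to C(M)$ of rank $O(KR^{n-1})$ such that
\[
	|Qf(x) - Ff(x)| \lesssim K^{-A} R^{2n} \|f\|_\infty \qquad \text{ for all $x \in B$.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|f\|_\infty = 1$. We may assume $A \geq 2n+2$.

We begin with (1). If $x \notin 2B$, then $Tf(x) = -S_{-1}(\psi S_{-3} f)(x)$ and $d(x,B) \geq d(x,x_0)/2$. Two applications of \eqref{locality} give $|Tf(x)| \lesssim R^{2n} (K d(x,x_0)/r)^{-A}$, which suffices.

If $x \in 2B$, then $w(x) \lesssim 1$. Split $f = f' + f''$ with $f' = \one_{2B} f$. By \eqref{locality}, $\|\psi S_{-3} f''\|_\infty \lesssim K^{-A} R^n$, and hence $\|Tf''\|_\infty \lesssim K^{-A} R^{2n}$. Next let $v = \psi S_{-3} f'$. We have $S_{-3}f' \in E_{\lambda - 2\kappa}$ and $\|S_{-3}f'\|_2 \lesssim r^{n/2}$, so Lemma \ref{thin triangles} with $\nu = 1/r$ gives
\[
	\|\one_{[\lambda - \kappa,\infty)}(P) v\|_2 \lesssim K^{-A} r^{n/2} \qquad \text{ and } \qquad \|\one_{[2^i\lambda,\infty)}(P) v\|_2 \lesssim (2^i R)^{-A} r^{n/2} \quad \text{ for $i \geq 1$.}
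\]
The multiplier of $1 - S_{-1}$ is supported in $[\lambda - \kappa, \infty)$. We split it into dyadic pieces and apply \eqref{sup bound} to each, obtaining
\[
	\|Tf'\|_\infty \lesssim K^{-A} R^{n/2} + \sum_{i \geq 1} (2^i R)^{n/2 - A} \lesssim K^{-A} R^{n/2}.
\]
This proves (1).

For (2), choose a smooth function $\theta$ which equals $1$ on $2B$, is supported in $3B$, and has $|\nabla^j \theta| \lesssim r^{-j}$. Let $\Pi = \one_{[\lambda - 4\kappa, \lambda + 2\kappa]}(P)$ and $u = \theta Q f$. We claim that
\begin{equation}\label{concentration}
	\|(1 - \Pi) u\|_2 \lesssim K^{-A} R^n r^{n/2}.
\end{equation}
To see this, split $f = f' + f''$, now with $f' = \one_{4B} f$. The part $\theta Q f''$ obeys this bound by \eqref{locality}. The function $Qf'$ has norm $O(r^{n/2})$, and its frequencies are at distance at least $\kappa$ from those of $1 - \Pi$. We apply Lemma \ref{thin triangles} to the frequencies above $\lambda + 2\kappa$, and its adjoint to those below $\lambda - 4\kappa$. This gives $\|(1-\Pi)\theta Q f'\|_2 \lesssim K^{-A} r^{n/2}$, and the claim follows.

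The operator $\mathcal C = \one_{3B} \Pi \one_{3B}$ satisfies $0 \leq \mathcal C \leq 1$. By \eqref{weyl}, its trace is
\[
	\int_{3B} \Pi(x,x) \, dV(x) \lesssim \kappa \lambda^{n-1} r^n = K R^{n-1}.
\]
So its spectral projection $\Pi_{\mathcal C}$ for the interval $[\frac12,1]$ has rank $O(KR^{n-1})$. Since $u$ is supported in $3B$,
\begin{equation}\label{projection}
	\|(1 - \Pi_{\mathcal C}) u\|_2 \leq 2 \|(1 - \mathcal C) u\|_2 \leq 2\|(1-\Pi)u\|_2.
\end{equation}
We define $F = S_1 \Pi_{\mathcal C} \theta Q$. Since $S_1 Q = Q$,
\[
	Qf - Ff = S_1 (1-\theta) Qf + S_1 (1 - \Pi_{\mathcal C}) u.
\]
On $B$, the first term is $O(K^{-A}R^{2n})$ by \eqref{locality}. The second term is $O(K^{-A} R^{3n/2})$ by \eqref{sup bound}, \eqref{concentration}, and \eqref{projection}.
\end{proof}

\section{The Determinant Computation of Proposition \ref{main prop}}\label{DETERMINANT}

We keep the notation of the last section and abbreviate $S = S_{-3}$. Since $S_{-1}$ has range in $E_\lambda$,
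\[
	G = 1 + S_{-1} \psi S
\]
is an operator on $E_\lambda$. It plays the role of multiplication by $e^\varphi$. We will bound its determinant from below in an orthonormal basis, and from above in the Lagrange basis. The idea of detecting the distribution of Fekete points by perturbing a determinant with a weight goes back to \cite{BBW}.

\subsection{The lower bound}

This is an instance of Berezin's inequality \cite{Berezin}.

\begin{lemma}\label{lower lemma}
We have $\det G > 0$ and
\[
	\log \det G \geq c_n \lambda^n \int_M \varphi \, dV - O(KR^{n-1}).
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be multiplication by $\psi$ followed by orthogonal projection onto $E_\lambda$. Since $S S_{-1} = S$, we have, with all determinants taken on $E_\lambda$,
\[
	\det G = \det(1 + S_{-1} \Psi S) = \det(1 + \Psi S) = \det(1 + S^{1/2} \Psi S^{1/2}).
\]
The last operator is self-adjoint. Let $u_1, \ldots, u_N$ be an orthonormal basis of its eigenvectors, and put $v_i = S^{1/2} u_i$. Then $\|v_i\|_2 \leq 1$, and the $i$th eigenvalue is
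\[
	(1 - \|v_i\|_2^2) \, e^0 + \int_M e^{\varphi} v_i^2 \, dV.
\]
This is an average of exponentials with respect to a probability measure. So it is positive, and by Jensen's inequality its logarithm is at least $\int \varphi v_i^2 \, dV$. Summing over $i$ gives
\[
	\log \det G \geq \int_M \varphi(x) S(x,x) \, dV(x).
\]
By \eqref{weyl}, $S(x,x) = c_n\lambda^n + O(\kappa\lambda^{n-1})$. The lemma follows because $\|\varphi\|_1 \lesssim r^n$.
\end{proof}

\subsection{The upper bound}

We use the following fact about matrices. If $Y = Y_1 + Y_2$ and $Y_1$ has rank at most $m$, then
\begin{equation}\label{matrix inequality}
	\log |\det(1 - Y)| \leq m \log(1 + \|Y\|) + \|Y_2\|_{\mathrm{tr}}.
\end{equation}
Indeed, $|\det(1-Y)| \leq \prod_i (1 + s_i(Y))$, where $s_1 \geq s_2 \geq \cdots$ denote singular values, and $s_{m+i}(Y) \leq s_i(Y_2)$ (see \cite{Simon}). Note that both the operator norm and the trace norm of a matrix are bounded by the sum of the absolute values of its entries.

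\begin{lemma}\label{upper lemma}
We have
\[
	\log \det G \leq \sum_{k=1}^N \varphi(x_k) + O(K R^{n-1} \log H).
\]
\end{lemma}

\begin{proof}
The matrix of $G$ in the basis $\ell_1, \ldots, \ell_N$ has entries $G\ell_k(x_j)$. We have $S_{-1}\psi S = \psi S - T$, and $S = 1 - Q$ on $E_\lambda$. Therefore
\[
	G\ell_k = e^\varphi \ell_k - \psi Q \ell_k - T\ell_k.
\]
We evaluate at $x_j$ and take the factor $e^{\varphi(x_j)}$ out of the $j$th row. We then conjugate by the diagonal matrix with entries $w_j = w(x_j)$, which does not change the determinant. The result is
\[
	\det G = \exp\Big( \sum_k \varphi(x_k) \Big) \det(1 - Y), \qquad Y_{jk} = \frac{w_j}{w_k} e^{-\varphi(x_j)} \big( \psi Q\ell_k + T\ell_k \big)(x_j).
\]
The conjugation makes the entries summable in $k$, even though we know nothing about the decay of $\ell_k$.

With $F$ as in Lemma \ref{edge lemma}, let
\[
	(Y_1)_{jk} = \frac{w_j}{w_k} e^{-\varphi(x_j)} \psi(x_j) F\ell_k(x_j) \qquad \text{ and } \qquad Y_2 = Y - Y_1.
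\]
The rank of $Y_1$ is at most that of $F$, which is $O(KR^{n-1})$. If $\psi(x_j) \neq 0$, then $x_j \in B$ and $w_j \lesssim 1$. Since $\|\ell_k\|_\infty \leq \Lambda$, Lemma \ref{edge lemma} and \eqref{locality} give
\[
	|Y_{jk}| \lesssim \frac{\Lambda R^{2n}}{w_j w_k} \qquad \text{ and } \qquad |(Y_2)_{jk}| \lesssim K^{-A} \frac{\Lambda R^{2n}}{w_j w_k}.
\]
By \eqref{crude count},
\[
	\sum_k \frac{1}{w_k} \lesssim \sum_{i \geq 0} 2^{-i(n+1)} (2^i H)^n \lesssim H^n.
\]
Hence $\|Y\| \lesssim H^{4n}$ and $\|Y_2\|_{\mathrm{tr}} \lesssim K^{-A} H^{4n}$. Since $K = H^{\epsilon/2}$, the latter is $O(1)$ once $A \geq 8n/\epsilon$. The lemma now follows from \eqref{matrix inequality}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main prop}]
Lemmas \ref{lower lemma} and \ref{upper lemma} give
\[
	-\sigma(\varphi) \lesssim K R^{n-1} \log H \lesssim H^\epsilon R^{n-1}.
\]
The same bound applies to the bump $-\varphi$, and $H^\epsilon R^{n-1} = \Lambda^\epsilon (\lambda r)^{n-1+\epsilon}$.
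\end{proof}

\section{Proof of Theorem \ref{sampling theorem}}

We follow the scheme of \cite{MO, OP}, with \eqref{wyman} in place of \eqref{product property}. Let $\Pi_\tau$ be the orthogonal projection onto $E_\tau$. Suppose that $\tau_1 + \tau_2$ is comparable to $\lambda$ and that $\tau \geq (1 + \eta/4)(\tau_1 + \tau_2)$. We claim that
\begin{equation}\label{approximate product}
	\|fg - \Pi_\tau(fg)\|_\infty \lesssim \lambda^{-A} \|f\|_\infty \|g\|_\infty \qquad \text{ for $f \in E_{\tau_1}$ and $g \in E_{\tau_2}$.}
\end{equation}
To see this, expand $f$ and $g$ in eigenfunctions and apply \eqref{wyman}, with parameters $2^i\tau_1$ and $2^i\tau_2$, to each of the $O(\lambda^{2n})$ resulting products. This gives $\|(1 - \Pi_{2^i\tau})(fg)\|_2 \lesssim (2^i\lambda)^{-A}\|f\|_2\|g\|_2$ for all $i \geq 0$ and all $A$. The claim follows on applying \eqref{sup bound} to each dyadic piece and summing.

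Let $m(s) = \chi(8|s|/(\eta\lambda) - 1)$, and define
\[
	p_x(y) = \frac{m(P)(x,y)}{m(P)(x,x)} \qquad \text{ and } \qquad a(x,y) = (1 + \lambda \, d(x,y))^{-n-1}.
\]
Then $p_x \in E_{\eta\lambda/4}$ and $p_x(x) = 1$. By \eqref{weyl} and Lemma \ref{kernel lemma}, $|p_x(y)| \lesssim a(x,y)$ for large $\lambda$. Since $\Lambda = 1$, the points of $X$ are $c/\lambda$-separated. So $\sum_k a(x,x_k) \lesssim 1$ and $\int a(x,x_k) \, dV(x) \lesssim \lambda^{-n}$, and Schur's test gives
\begin{equation}\label{schur}
	\Big\| \sum_k |c_k| \, a(\cdot,x_k) \Big\|_p \lesssim \|c\|_{p,\lambda} \qquad \text{ and } \qquad \Big\| \Big( \lambda^n \int a(x_k,y) |f(y)| \, dV(y) \Big)_k \Big\|_{p,\lambda} \lesssim \|f\|_p.
\end{equation}

Let $f \in E_{(1-\eta)\lambda}$. The upper bound in (1) follows from the identity $f = \chi(P/\lambda - 1)f$, Lemma \ref{kernel lemma}, and \eqref{schur}. For the lower bound, fix $x$. By \eqref{approximate product}, the function $f p_x$ is uniformly within $O(\lambda^{-A}\|f\|_\infty)$ of some $h \in E_\lambda$. We evaluate the identity $h = \sum_k h(x_k)\ell_k$ at $x$ and use $|\ell_k| \leq 1$. Since $N \lesssim \lambda^n$ and $A$ is arbitrary, we obtain
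\[
	|f(x)| \lesssim \sum_k |f(x_k)| \, a(x,x_k) + \lambda^{-A} \|f\|_\infty.
\]
Now take $L^p$ norms. The first term is controlled by \eqref{schur}. By \eqref{nikolskii}, the second can be absorbed into the left side when $\lambda$ is large.

For (2), set $q_k = \Pi_{(1+\eta)\lambda}(\ell_k p_{x_k})$. By \eqref{approximate product},
\[
	|q_k| \lesssim a(\cdot,x_k) \qquad \text{ and } \qquad q_k(x_j) = \delta_{jk} + O(\lambda^{-A}).
\]
For large $\lambda$, the matrix $(q_k(x_j))$ therefore has an inverse of norm at most $2$ on every $\ell^p$. Given $c$, let $c'$ solve $\sum_k q_k(x_j) c_k' = c_j$ for all $j$. By \eqref{schur}, the function $f = \sum_k c_k' q_k$ has the required properties. \qed

\appendix

\section{Review of Spectral Multipliers}\label{MULTIPLIERS}

H\"ormander's local Weyl law \cite{Hormander} states that, uniformly in $x \in M$ and $\mu \geq 1$,
\begin{equation}\label{weyl}
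	\sum_{\lambda_j \leq \mu} e_j(x)^2 = c_n \mu^n + O(\mu^{n-1}).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{sup bound}
	\|f\|_\infty \lesssim \mu^{n/2} \|f\|_2 \qquad \text{ for $f \in E_\mu$.}
\end{equation}
The following bound comes from finite propagation speed, as in \cite{CGT}.

\begin{lemma}\label{kernel lemma}
Let $1 \leq \kappa \leq \lambda$. Let $m$ be an even smooth function supported in $[-2\lambda,2\lambda]$ with $|m^{(j)}| \lesssim \kappa^{-j}$ for all $j \geq 0$. Then
\[
	|m(P)(x,y)| \lesssim \lambda^n (1 + \kappa \, d(x,y))^{-A}.
\]
\end{lemma}

\begin{proof}
Write $d = d(x,y)$. If $\kappa d \leq 1$, the bound follows from \eqref{weyl}. Otherwise, choose an even Schwartz function $\rho$ whose Fourier transform is supported in $(-1,1)$ and equals $1$ near $0$. Let $m_d$ be the convolution of $m$ with $s \mapsto d\,\rho(ds)$. The operator $m_d(P)$ is a superposition of the operators $\cos tP$ with $|t| < d$, so its kernel vanishes at $(x,y)$.

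All moments of $\rho$ of positive order vanish, so Taylor's formula gives $|m - m_d| \lesssim (\kappa d)^{-A}$. For $|s| \geq 4\lambda$, we have $m(s) = 0$ and $|m_d(s)| \lesssim (d|s|)^{-A-n-1}$. Hence
\[
	|m(s) - m_d(s)| \lesssim (\kappa d)^{-A} (1 + |s|/\lambda)^{-n-1}.
\]
We sum this against $|e_j(x) e_j(y)|$ over dyadic ranges of $\lambda_j$, using \eqref{weyl}, to finish the proof.
\end{proof}

Taking $m(s) = (s/\lambda)^2 \chi(|s|/\lambda - 1)$ and $\kappa = \lambda$ shows that $\|\Delta f\|_\infty \lesssim \lambda^2 \|f\|_\infty$ for $f \in E_\lambda$. The interior gradient estimate on balls of radius comparable to $1/\lambda$ reads $\|\nabla f\|_\infty \lesssim \lambda\|f\|_\infty + \lambda^{-1}\|\Delta f\|_\infty$. Together these give Bernstein's inequality,
\begin{equation}\label{bernstein}
	\|\nabla f\|_\infty \lesssim \lambda \|f\|_\infty \qquad \text{ for $f \in E_\lambda$.}
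\end{equation}
In particular $|f| \geq \frac12\|f\|_\infty$ on some ball of radius $c/\lambda$. Hence, for every $p > 0$,
\begin{equation}\label{nikolskii}
	\|f\|_\infty^p \leq C 2^p \lambda^n \int_M |f|^p \, dV \qquad \text{ for $f \in E_\lambda$.}
\end{equation}

\end{document}
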